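\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Real}{Re}

\title{Degeneracy-Independent Area Law and Ground-State Algorithm for Gapped Quantum Spin Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study gapped quantum spin chains whose ground space has arbitrary, possibly exponential, dimension. We prove that the maximally mixed ground state obeys a strict area law: its mutual information across a cut, and even its unsmoothed max-information, is bounded in terms of the gap and the local dimension alone. This removes the logarithmic correction in the theorem of Arad, Firanko, and Jain. The state has matrix product approximations of subpolynomial bond dimension.

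We also give a deterministic algorithm that approximates the ground energy and a ground state in polynomially many arithmetic operations, whatever the degeneracy. Earlier algorithms required a degeneracy at most polynomial in the length. Both results use energy truncation together with volume-independent estimates on the overlap of subspaces. Neither frustration-freeness nor translation invariance is assumed.
\end{abstract}

\section{Introduction}
A unique gapped ground state of a spin chain has bounded entanglement entropy \cite{Hastings,AKLV} and can be computed in polynomial time \cite{LVV}. A gap, however, does not limit the dimension $N$ of the ground space. On $n$ sites, $N$ can be exponential in $n$, as in constrained chains and flat-band models. The extensions of the two theorems in \cite{Huang,CF,ALVV,Abrahamsen} deteriorate with $N$ and give no information in this regime.

Arad, Firanko, and Jain \cite{AFJ} obtained a bound free of $N$ by considering the maximally mixed ground state $\rho=P/N$, where $P$ is the ground-space projection. They showed that its mutual information across a cut $L|R$ is $O(\log|L|)$.

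This leaves two questions. Does $\rho$ obey an area law without the logarithm? Can a ground state be found in polynomial time with no bound on $N$? We answer both affirmatively.

\subsection{A degeneracy-dependent obstruction}
The standard tool is an approximate ground-space projection (AGSP), an operator $K$ of small Schmidt rank with $\|K-P\|\leq\epsilon$. For $N=1$ it drives vectors toward one fixed target. For large $N$ there are two difficulties.

First, $K-P$ may have size $\epsilon$ on a space of dimension exponentially larger than $N$, so $K$ need not approximate $P$ in relative trace norm. Restricting $K$ to a product of two subspaces does not cure this. For example, give each site a flag bit and a data bit, and force neighboring flags to agree. Force the data to vanish on the left half if the flag is $0$, and on the right half if it is $1$. Then $N=2^{n/2+1}$, while every product subspace containing the ground space has dimension at least $2^n$.

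Second, an AGSP does not remove entanglement inside the ground space, and individual ground states can obey a volume law, as $H=0$ shows. An algorithm that applies AGSPs repeatedly may drift toward such states. Its bond dimensions can then no longer be truncated.

\subsection{Spectral-overlap method and main results}
Our starting point is the method of Ukai \cite{Ukai}. She compares a Hamiltonian with its energy truncation through the overlap of their spectral subspaces, with constants that depend only on the boundary, and draws conclusions by comparing ranks. Such estimates hold for a whole subspace at once, so they do not see its dimension. We use this method to obtain an AGSP, and then resolve each of the two difficulties by a further overlap estimate.

For the area law we construct a projection of the form $Z=\sum_iE_i\otimes(F_i-F_{i+1})$, which we call a staircase. The leakage $\|(I-Z)P\|$ is small, while the number of steps and the ratio $\Rank(Z)/N$ are bounded independently of $n$ and $N$. Multiplication by $Z$ turns an operator-norm approximation of $P$ into a relative approximation in every Schatten norm (Theorem \ref{thm_main}).

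\paragraph{Entropic form of the main estimate.}
For gap $\gamma$ and local dimension $d$, Theorem \ref{thm_area} gives
\[
\mathcal I(L:R)_\rho\leq C\gamma^{-1}\log^4(2d/\gamma)
\]
with an absolute constant $C$.
\medskip

For the algorithm (Theorem \ref{thm_alg}) we sweep from left to right and keep a small subspace of the processed sites, with projection $\Pi$. We do not follow a particular ground state. We follow the top eigenvalues of the overlap operator $\Pi P\Pi$. Sharp spectral filters of this operator still have small approximate Schmidt rank across a cut $O(\log n)$ sites further right. Consequently each step loses only an additive, inverse-polynomial amount of overlap, and earlier tensors never have to be changed.

\subsection{Relation to previous work on area laws}
Huang \cite{Huang} treated constant degeneracy. The bounds of \cite{ALVV,Abrahamsen} hold for every ground state and contain a term of order $\log N$. We obtain this term with the optimal coefficient $1/2$. The recent two-dimensional area law \cite{OpenAI} assumes a unique ground state.

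The closest result is \cite{AFJ}. It bounds the $\epsilon$-smoothed max-information of $\rho$ by $O(\log|L|+\log(1/\epsilon))$ and approximates $\rho$ in trace norm with Schmidt rank $\poly(|L|/\epsilon)$. We remove the smoothing and the dependence on $|L|$, and lower the Schmidt rank to $\epsilon^{-o(1)}$.

Energy truncation and the AGSP built from it are due to \cite{AKLV,AKL}; see \cite{ALVV} for degenerate ground spaces. We claim no novelty for Lemmas \ref{lem_trunc} and \ref{lem_agsp}. We prove them because we need their explicit form and their uniformity in the volume, a point that requires care \cite[Appendix A]{Ukai}. The new step is Lemma \ref{lem_stair}. Its determinant argument is in the spirit of rank bounds for perturbed identity matrices \cite{Alon}.

\subsection{Relation to previous algorithmic work}
Landau, Vazirani, and Vidick \cite{LVV} treated $N=1$. Chubb and Flammia \cite{CF} treated constant $N$, and Arad, Landau, Vazirani, and Vidick \cite{ALVV} treated $N\leq\poly(n)$. These algorithms truncate bonds by appealing to an entanglement bound for a fixed target space.

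We take the sweep, the viable subspaces, and the use of a net from \cite{LVV}. We also use Hastings' energy filters \cite{HastingsLocal} and Osborne's circuits \cite{Osborne}. Keeping a few representatives rather than all partial solutions resembles rank-based dynamic programming \cite{BCKN}. The new step is Proposition \ref{prop_step}, in which a filter of $\Pi P\Pi$ replaces bond truncation.

\subsection{Organization of the paper}
Section \ref{S_notation} fixes the setting and records two elementary lemmas. Section \ref{S_area} proves the area law, and Section \ref{S_alg} gives the algorithm. The appendices contain the constructions that follow established lines.

\section{Notation and general setup}\label{S_notation}
We consider $n\geq2$ sites of dimension $d\geq2$. The Hilbert space of a set $A$ of sites is $\cH_A$. The Hamiltonian is
\[
H=\sum_{x=1}^{n-1}h_x,\qquad 0\leq h_x\leq I,
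\]
where $h_x$ acts on the sites $x,x+1$. We put $h_x=0$ for all other integers $x$. We write $e_0$ for the lowest eigenvalue of $H$, and $E^A(\cdot)$ for the spectral projections of a Hermitian operator $A$.

\begin{assumption}\label{ass_gap}
There are $\gamma\in(0,1]$ and $\beta\in[0,\gamma/4]$ such that the spectrum of $H$ lies in $[e_0,e_0+\beta]\cup[e_0+\gamma,\infty)$.
\end{assumption}

This assumption is in force throughout. We set
\[
P:=E^H[e_0,e_0+\beta],\qquad N:=\Rank(P),\qquad \rho:=P/N,
\]
and call $\Ran P$ the ground space.

\begin{remark}
Exact degeneracy is the case $\beta=0$. Allowing $\beta>0$ covers split ground levels. No gap is assumed for any subchain. Bounded finite-range interactions reduce to our setting by grouping sites, shifting, and rescaling.
\end{remark}

The cut $k$ separates $L=[1,k]$ from $R=(k,n]$. The Schmidt rank $\SR(X)$ is the least number of terms in a decomposition $X=\sum_iA_i\otimes B_i$ across the cut. For a unit vector $v$ on one side, the slice $\langle v|X|v\rangle$ is an operator on the other side. We write $\|\cdot\|_p$ for Schatten norms, $\|\cdot\|$ for the operator norm, and $\Real X=(X+X^*)/2$. The von Neumann entropy is $S$ and the mutual information is $\mathcal I$. MPS and MPO stand for matrix product state and matrix product operator. The letter $C$ denotes absolute constants that may change from line to line.

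\subsection{Preliminary lemmas on overlaps and slices}
The first lemma is standard. Its rank statement appears in \cite{ALVV,Ukai}.

\begin{lemma}\label{lem_overlap}
Let $Q,Q'$ be projections on a finite-dimensional space with $\|(I-Q)Q'\|<1$. Then $\Rank(Q')\leq\Rank(Q)$. If the ranks are equal, then $\|Q-Q'\|=\|(I-Q)Q'\|$.
\end{lemma}
\begin{proof}
The map $Q:\Ran Q'\to\Ran Q$ is injective. If the ranks agree, this map and its adjoint have the same least singular value, so $\|(I-Q')Q\|=\|(I-Q)Q'\|$. Finally, the two terms of $Q-Q'=Q(I-Q')-(I-Q)Q'$ have orthogonal ranges and orthogonal supports.
\end{proof}

The second lemma applies Auerbach's maximal-determinant argument to a positive operator.

\begin{lemma}\label{lem_slice}
Let $X\geq0$ act on a tensor product of two finite-dimensional spaces. Suppose $\|X-K\|\leq\epsilon$ for a Hermitian $K$ with $\SR(K)\leq D$. Then there are at most $D$ unit vectors $v_i$ in the first factor such that
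\[
X\leq I\otimes\sum_i\langle v_i|X|v_i\rangle+(D+1)\epsilon I.
\]
\end{lemma}
\begin{proof}
The left factors of a minimal decomposition of $K$ span a space closed under adjoints. Let $A_1,\dots,A_{D'}$, $D'\leq D$, be a Hermitian basis of it. Choose unit vectors $v_1,\dots,v_{D'}$ maximizing $|\det(\langle v_j,A_iv_j\rangle)_{ij}|$. The maximum is positive, because vector states separate operators.

After a real change of basis we have $\langle v_j,A_iv_j\rangle=\delta_{ij}$. Replacing $v_i$ by any unit vector $v$ and using maximality gives $|\langle v,A_iv\rangle|\leq1$. Thus $\|A_i\|\leq1$ and $K=\sum_iA_i\otimes\langle v_i|K|v_i\rangle$. It follows that
\[
\Big\|X-\sum_iA_i\otimes\langle v_i|X|v_i\rangle\Big\|\leq(D+1)\epsilon.
\]
Since $A_i\leq I$ and the slices of $X$ are positive, the claim follows.
\end{proof}

\section{Area Law}\label{S_area}
\subsection{Setup}
Fix a cut $k$. For $\epsilon\in(0,1)$ put
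\[
S_0:=\gamma^{-1}\log^4(2d/\gamma),\qquad
\tau(\epsilon):=1+\frac{\log(1/\epsilon)}{S_0},\qquad
\Theta(\epsilon):=S_0\,\tau(\epsilon)^{3/4}\log(2\tau(\epsilon)).
\]
We have $S_0\geq1$. For every $\kappa>0$ there is $C_\kappa$ with
\begin{equation}\label{eq_sublinear}
\Theta(\epsilon)\leq\kappa\log(1/\epsilon)+C_\kappa S_0.
\end{equation}

Given an integer $\ell\geq1$, define
\[
H_-:=\sum_{x<k-\ell}h_x-e_-,\qquad
H_\partial:=\sum_{|x-k|\leq\ell}h_x,\qquad
H_+:=\sum_{x>k+\ell}h_x-e_+,
\]
where $e_\pm$ is the integer part of the lowest eigenvalue of the corresponding sum. Then $H_\pm\geq0$. The operator $H':=H-e_--e_+=H_-+H_\partial+H_+$ has lowest eigenvalue $e_0'\in[0,2\ell+3]$.

\begin{definition}[Energy-truncated Hamiltonian]
For $M>0$, let $\bar H_\pm:=\min(H_\pm,M)$ and $\bar H:=\bar H_-+H_\partial+\bar H_+$.
\end{definition}

With $B:=2M+2\ell+4$, we have $0\leq\bar H\leq H'$ and $\|\bar H\|\leq B-3$.

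\subsection{Main Theorem}
\begin{theorem}\label{thm_main}
For every cut and every $\eta\in(0,1)$ there is an operator $P_\eta$ with $\log\SR(P_\eta)\leq C\Theta(\eta)$ such that
\[
\|P-P_\eta\|_p\leq\eta\,\|P\|_p\qquad\text{for all }1\leq p\leq\infty.
\]
\end{theorem}

Let $s_1\geq s_2\geq\cdots$ be the Schmidt coefficients of $\sqrt\rho$ for the Hilbert--Schmidt inner product. They are the Schmidt coefficients of the canonical purification of $\rho$, and $\sum_is_i^2=1$.

\begin{theorem}\label{thm_area}
The following hold for every $n$, every $N$, and every cut.
\begin{itemize}
\item[(i)] For each $\alpha\in(0,1)$, we have $\log\sum_is_i^{2\alpha}\leq C_\alpha S_0$.
\item[(ii)] If a set $A$ of sites has $b$ boundary bonds, then $\mathcal I(A:A^c)_\rho\leq CS_0\,b$.
\item[(iii)] There are states $\sigma_L,\sigma_R$ with $\rho\leq e^{CS_0}\,\sigma_L\otimes\sigma_R$.
\item[(iv)] Every unit vector in $\Ran P$ has entanglement entropy at most $\frac12\log N+CS_0$.
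\item[(v)] For each $\epsilon\in(0,1)$ there is an MPO $X$ of bond dimension at most $e^{C\Theta(\epsilon/n)}$ with $\|XX^*-\rho\|_1\leq\epsilon$. For fixed $d,\gamma$, this bond dimension is $(n/\epsilon)^{o(1)}$.
\end{itemize}
\end{theorem}

The coefficient $1/2$ in (iv) is attained by $H=0$ at the middle cut.

\begin{proof}
(i): Take $p=2$ in Theorem \ref{thm_main} and use \eqref{eq_sublinear}. This gives $s_i\leq\eta$ whenever $i>e^{C_\alpha S_0}\eta^{-\alpha}$. Hence $s_i^\alpha\leq e^{C_\alpha S_0}/i$. Now square and sum over $i$.

(ii): Regard $\sqrt\rho$ as a pure state of a chain with local dimension $d^2$. By (i) with $\alpha=1/2$, its entropy across each cut is at most $CS_0$. The complement of an interval consists of at most two end segments, and $A$ is a union of intervals. By subadditivity, the entropy of $A$ in this pure state is at most $CS_0b$. Its mutual information is twice that entropy, and does not increase when the purifying sites are discarded.

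(iii): Write $\sqrt\rho=\sum_is_iX_i\otimes Y_i$ with $\|X_i\|_2=\|Y_i\|_2=1$, and put $z:=\sum_is_i^{2/3}$. The Cauchy--Schwarz inequality gives
\[
\rho\leq z\sum_is_i^{4/3}X_iX_i^*\otimes Y_iY_i^*
\leq z\Big(\sum_is_i^{2/3}X_iX_i^*\Big)\otimes\Big(\sum_is_i^{2/3}Y_iY_i^*\Big).
\]
The right-hand side is $z^3$ times a product state, and $\log z\leq CS_0$ by (i).

(iv): For such a vector $\psi$, part (iii) gives $|\psi\rangle\langle\psi|\leq P\leq Ne^{CS_0}\sigma_L\otimes\sigma_R$. So the relative entropy of $\psi$ with respect to $\sigma_L\otimes\sigma_R$ is at most $\log N+CS_0$. It dominates $\mathcal I(L:R)_\psi$, which is twice the entanglement entropy.

(v): If the squared Schmidt coefficients of a unit vector beyond the first $D$ sum to at most $\eta^2$ at every cut, then an MPS of bond dimension $D$ lies within distance $\sqrt{2n}\,\eta$ of it \cite[Lemma 1]{VC}. Apply this to $\sqrt\rho$ with $\eta=\epsilon/(5n)$. We get $\|X-\sqrt\rho\|_2\leq\epsilon/3$, and hence $\|XX^*-\rho\|_1\leq\epsilon$.
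\end{proof}

\subsection{Lemmas and Proof of Theorem \ref{thm_main}}
The proof uses three lemmas. The first compares the ground space with a spectral subspace of $\bar H$.

\begin{lemma}\label{lem_trunc}
Let $\bar P:=E^{\bar H}(-\infty,e_0'+3\gamma/4]$, and suppose $\zeta:=27\gamma^{-1}Be^{\ell+4-M/4}\leq1/2$. Then $\|P-\bar P\|\leq\zeta$, and the spectrum of $\bar H$ on $\Ran\bar P$ lies in $[e_0'-\gamma/4,e_0'+\gamma/4]$.
\end{lemma}

We prove it in Subsection \ref{SS_trunc}. The polynomial method of \cite{AKLV} then yields the next lemma; see Appendix \ref{S_agsp}.

\begin{lemma}\label{lem_agsp}
For each $\epsilon\in(0,1)$ there are $\ell$, $M$, and a real polynomial $\mathfrak q$, depending only on $\epsilon,d,\gamma$, such that $K_\epsilon:=\mathfrak q(\bar H-e_0')$ satisfies
\[
\|K_\epsilon-P\|\leq\epsilon,\qquad \SR(K_\epsilon)\leq D_\epsilon:=\lceil e^{C\Theta(\epsilon)}\rceil.
\]
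\end{lemma}

The third lemma involves neither a Hamiltonian nor a geometry.

\begin{lemma}[Staircase]\label{lem_stair}
Let $P$ be any projection of rank $N$ on a finite-dimensional space $\cH_L\otimes\cH_R$. Suppose $\|P-K\|\leq\epsilon$, where $0<\epsilon\leq1$ and $K$ is Hermitian with $\SR(K)\leq D$ for an integer $D\geq1$. Then there is a projection $Z$ with
\[
\SR(Z)\leq2D,\qquad \Rank(Z)\leq\frac{3D^2}{\epsilon}N,\qquad \|(I-Z)P\|^2\leq10D^3\sqrt\epsilon.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Put $\epsilon:=\exp(-C_1S_0\tau(\eta))\leq(\eta/e)^{C_1}$. By \eqref{eq_sublinear}, a large absolute constant $C_1$ ensures that $D_\epsilon\leq\epsilon^{-1/12}$ and $4\epsilon^{1/8}\leq\eta/2$. Apply Lemma \ref{lem_stair} to $K_\epsilon$ and set $P_\eta:=K_{\epsilon^2}Z$. Then $\SR(P_\eta)\leq2D_\epsilon D_{\epsilon^2}\leq e^{C\Theta(\eta)}$, and
\[
P-P_\eta=P(I-Z)+(P-K_{\epsilon^2})Z.
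\]
The first term has rank at most $N$ and norm at most $4\epsilon^{1/8}$. The second has rank at most $3\epsilon^{-7/6}N$ and norm at most $\epsilon^2$. Therefore
\[
\|P-P_\eta\|_p\leq(4\epsilon^{1/8}+3\epsilon^{5/6})N^{1/p}\leq\eta\|P\|_p.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem_stair}}
\begin{proof}
Put $\kappa:=3D\sqrt\epsilon$. We construct projections $E_i$ on $\cH_L$ and $I=F_1\geq F_2\geq\cdots$ on $\cH_R$. Given $F_i\neq0$, define
\[
\omega_i:=\frac{F_i}{\Rank(F_i)},\qquad
a_i:=\tr_R[P(I\otimes\omega_i)],\qquad
E_i:=E^{a_1+\dots+a_i}(\epsilon,\infty).
\]
The operators $a_j$ are positive, and $\tr a_j\leq N/\Rank(F_j)\leq N/\Rank(F_i)$ for $j\leq i$. By Markov's inequality,
\begin{equation}\label{eq_area_step}
\Rank(E_i)\Rank(F_i)\leq iN/\epsilon.
\end{equation}

Apply Lemma \ref{lem_slice} to the compressions of $P$ and $K$ to $\Ran(I-E_i)\otimes\Ran F_i$. Let $\alpha_i$ be the sum of the rank-one projections onto the resulting vectors, with $\alpha_i=0$ if $E_i=I$. Thus $\alpha_i\geq0$ is supported in $\Ran(I-E_i)$, and $\tr\alpha_i\leq D$. Define
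\[
b_i:=F_i\tr_L[P(\alpha_i\otimes I)]F_i,\qquad F_{i+1}:=E^{b_i}(D\kappa,\infty).
\]
For $Q_i:=(I-E_i)\otimes(F_i-F_{i+1})$, Lemma \ref{lem_slice} gives
\begin{equation}\label{eq_leak_step}
\|Q_iPQ_i\|\leq D\kappa+(D+1)\epsilon\leq5D^2\sqrt\epsilon.
\end{equation}

We claim that $F_{J+1}=0$ for some $J\leq2D$. Otherwise the $2D\times2D$ matrix
\[
T_{ij}:=D^{-1}\tr[P(\alpha_i\otimes\omega_{j+1})],\qquad1\leq i,j\leq2D,
\]
is defined. Its entries lie in $[0,1]$, and
\[
T_{ii}=D^{-1}\tr(b_i\omega_{i+1})>\kappa,\qquad
T_{ij}=D^{-1}\tr(\alpha_ia_{j+1})\leq\epsilon\quad(j<i).
\]
The last bound holds because $a_{j+1}\leq a_1+\dots+a_i$ and $\alpha_i$ is supported in $\Ran(I-E_i)$.

Let $T'$ be the upper triangular part of $T$, including the diagonal. Replacing $P$ by $K$ in the definition of $T$ gives a matrix of rank at most $D$ whose entries are within $2\epsilon$ of those of $T'$. Hence the $D$ smallest singular values of $T'$ are at most $4D\epsilon$. The other $D$ are at most $2D$. It follows that
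\[
(9D^2\epsilon)^D=\kappa^{2D}<\det T'\leq(8D^2\epsilon)^D,
\]
a contradiction. This proves the claim.

Set $Z:=\sum_{i=1}^JE_i\otimes(F_i-F_{i+1})$. This is a projection of Schmidt rank at most $2D$. By \eqref{eq_area_step}, its rank is at most $D(2D+1)N/\epsilon\leq3D^2N/\epsilon$. Finally $I-Z=\sum_iQ_i$, so \eqref{eq_leak_step} gives
\[
\|(I-Z)P\|^2\leq\sum_{i=1}^J\|PQ_iP\|=\sum_{i=1}^J\|Q_iPQ_i\|\leq10D^3\sqrt\epsilon.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem_trunc}}\label{SS_trunc}
We follow the scheme of \cite{Ukai}: imaginary-time conjugation of a boundary term, Markov's inequality, and a comparison of ranks. We make two changes. The two sides are truncated separately, which keeps Schmidt ranks small. The spectral-window term in the overlap bound is absorbed into the left-hand side.

\begin{proof}
The only term of $\bar H$ that can fail to commute with $H_-$ is $h:=h_{k-\ell}$. The $j$th commutator with $H_-$ involves at most $j$ terms of $H_-$, so $\|\operatorname{ad}_{H_-}^j(h)\|\leq2^jj!$. Hence $\|e^{H_-/4}he^{-H_-/4}\|\leq2$.

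Let $\tilde h:=e^{\bar H_-/4}he^{-\bar H_-/4}$ and $Q_\pm:=E^{H_\pm}[0,M)$. Then $\|\tilde h(I-Q_-)\|\leq1$ and
\[
\tilde hQ_-=e^{(\bar H_--H_-)/4}\big(e^{H_-/4}he^{-H_-/4}\big)Q_-.
\]
Thus $\|\tilde h\|\leq3$.

Put $p:=e_0'+3\gamma/4\leq2\ell+4$ and $Y:=e^{\bar H_-/4}\bar P$. From $(\bar H+\tilde h-h)Y=Y\bar H\bar P$ we get $\|\bar HY\|\leq(p+4)\|Y\|$. Choose a unit vector $\psi$ such that $\phi:=Y\psi$ has norm $\|Y\|$. Then
\[
\langle\phi,\bar H_-\phi\rangle\leq\langle\phi,\bar H\phi\rangle\leq(p+4)\|\phi\|^2.
\]
By Markov's inequality, $\|Y\|\leq\sqrt2\,\|E^{\bar H_-}[0,2p+8]\phi\|\leq\sqrt2\,e^{\ell+4}$. Also $\|(I-Q_-)\bar P\|\leq e^{-M/4}\|Y\|$. The same argument applies on the right. With $Q:=Q_-Q_+$ we obtain
\[
\|(I-Q)\bar P\|\leq\vartheta:=3e^{\ell+4-M/4}.
\]

Since $H'Q=\bar HQ$, the operator $X:=(I-P)Q\bar P$ satisfies
\[
H'X=X\bar H\bar P+(I-P)\big[(I-Q)\bar P\bar H-\bar H(I-Q)\bar P\big].
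\]
On $\Ran(I-P)$ we have $H'\geq e_0'+\gamma$. Therefore $(e_0'+\gamma)\|X\|\leq p\|X\|+2B\vartheta$, and
\[
\|(I-P)\bar P\|\leq\|X\|+\vartheta\leq9B\vartheta/\gamma=\zeta.
\]

Lemma \ref{lem_overlap} gives $\Rank(\bar P)\leq N$. Since $\bar H\leq H'$, at least $N$ eigenvalues of $\bar H$ are at most $e_0'+\gamma/4$. So these are all the eigenvalues on $\Ran\bar P$, the two ranks agree, and $\|P-\bar P\|\leq\zeta$.

Finally, for a unit vector $\psi\in\Ran\bar P$,
\[
e_0'(1-\vartheta^2)\leq\langle Q\psi,H'Q\psi\rangle=\langle Q\psi,\bar HQ\psi\rangle\leq\langle\psi,\bar H\psi\rangle+2B\vartheta.
\]
Thus $\langle\psi,\bar H\psi\rangle\geq e_0'-3B\vartheta\geq e_0'-\gamma/4$.
\end{proof}

\section{Algorithm}\label{S_alg}
\subsection{Setup}
In this section $d$ and $\gamma$ are fixed, and the symbols $O(\cdot)$ and $\poly(\cdot)$ may depend on them. We count arithmetic operations. Orthonormalization, diagonalization, and functional calculus for matrices of polynomial size are treated as exact operations of polynomial cost. Inner products of MPS and their images under MPOs are computed by the usual contractions.

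The input consists of the terms $h_x$, an integer $m\geq1$, and $\epsilon\in(0,1)$. The numbers $e_0$, $\beta$, and $N$ are not given. We put $m':=\min(m,N)$. For a subspace $V\subset\cH_{[1,j]}$, let $\Pi_V$ be the projection onto $V$, tensored with the identity on the remaining sites.

\begin{definition}[Viable subspace]
A subspace $V\subset\cH_{[1,j]}$ is $a$-viable if $\Pi_VP\Pi_V$ has at least $m'$ eigenvalues in $[a,1]$, counted with multiplicity.
\end{definition}

\subsection{Main Theorem}
\begin{theorem}\label{thm_alg}
There is a deterministic algorithm that uses $\poly(n,m,1/\epsilon)$ operations and outputs
\begin{itemize}
\item[(i)] a number $\hat e$ with $e_0\leq\hat e\leq e_0+\beta+\epsilon$;
\item[(ii)] exactly $\min(m,N)$ orthonormal MPS, such that every unit vector $\psi$ in their span satisfies $\|(I-P)\psi\|\leq\epsilon$.
\end{itemize}
\end{theorem}

For $\beta=0$ and $m=1$, we obtain the ground energy and a ground state with no restriction on $N$. For $m>N$, we obtain $N$ and an approximate basis of the ground space.

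\begin{remark}
The term $\beta$ in (i) cannot be expected to disappear. Any chain multiplied by $\gamma/(4n)$ satisfies Assumption \ref{ass_gap} with $P=I$, and finding its lowest eigenvalue to inverse-polynomial accuracy is QMA-hard for a suitable fixed $d$ \cite{AGIK}. The theorem does not compute $N$ when $N$ is superpolynomial, and it does not construct the MPO of Theorem \ref{thm_area}(v). We leave these two questions open.
\end{remark}

\subsection{Lemmas and Proof of Theorem \ref{thm_alg}}
By \eqref{eq_sublinear} and Lemma \ref{lem_agsp}, we can fix a constant $\epsilon_*$ such that $D_*:=D_{\epsilon_*}$ satisfies
\begin{equation}\label{eq_star}
320D_*\epsilon_*\leq1.
\end{equation}
We need a coarse and a fine description of $P$. Both lemmas are proved in Appendix \ref{S_filters}.

\begin{lemma}\label{lem_net}
For each cut $k$, one can compute in $\poly(n)$ operations a list $\mathcal S_k$ of MPOs on $[1,k]$ with the following property. For every unit vector $u\in\cH_{(k,n]}$, some $\Sigma\in\mathcal S_k$ satisfies $\|\langle u|P|u\rangle-\Sigma\|\leq2\epsilon_*$.
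\end{lemma}

\begin{lemma}\label{lem_filter}
Let $\delta\in(0,1/2)$. In $\poly(n/\delta)$ operations one can compute a positive integer $r=O(\log(n/\delta))$, a list of real pairs $(t_\nu,w_\nu)$, and unitary MPOs $U_{k,\nu}$ on $[1,k]$ for $1\leq k\leq n$, such that the following hold.
\begin{itemize}
\item[(a)] For every $y\in[e_0,e_0+\gamma/3]$, we have $\|\sum_\nu w_\nu e^{-it_\nu y}U_{n,\nu}-P\|\leq\delta$.
\item[(b)] If $r\leq k<n$ and $A$ acts on $[1,k-r]$, then $\|\sum_\nu w_\nu U_{k,\nu}AU_{k,\nu}^*P-PAP\|\leq\delta\|A\|$.
\item[(c)] If $r\leq k<n$, then $P$ is within $\delta$ of a sum of operators $AU_{k,\nu}\otimes A'$, where $A$ acts on $(k-r,k]$ and $A'$ acts on $(k,n]$.
\end{itemize}
\end{lemma}

We use Lemma \ref{lem_filter} with
\[
\eta:=\frac{\gamma\epsilon^2}{24n^2},\qquad\delta:=c\,\eta^3,
\]
where $c>0$ is sufficiently small in terms of $d,\gamma$. One step of the sweep is as follows.

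\begin{proposition}\label{prop_step}
Let $k=j+r<n$ and $a\in[3/4,1]$. Given $a$ and an orthonormal MPS basis of an $a$-viable subspace $V\subset\cH_{[1,j]}$, one can compute an $(a-2\eta)$-viable subspace
\[
V'\subset V\otimes\cH_{(j,k]}\qquad\text{with}\qquad\dim V'\leq m\cdot\poly(n/\epsilon).
\]
The dimension bound does not depend on $V$. The cost is polynomial in $n,m,1/\epsilon$ and the size of the description of $V$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm_alg}]
Start with $j=0$ and $V=\mathbb C$, which is $1$-viable. Apply Proposition \ref{prop_step} as long as $j+r<n$. The viability parameter stays above $1-2n\eta\geq3/4$. The subspaces are nested, so their inclusion isometries serve as MPS tensors. All bond dimensions are at most $d^r\max\dim V=m\cdot\poly(n/\epsilon)$. Hence the total cost is polynomial.

At the end, $W:=V\otimes\cH_{(j,n]}$ has polynomial dimension and is $(1-2n\eta)$-viable. Let $\hat e$ be the lowest eigenvalue of the compression of $H$ to $W$. Since $\|H-e_0\|\leq n$,
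\[
e_0\leq\hat e\leq e_0+\beta+2n^2\eta=e_0+\beta+\gamma\epsilon^2/12.
\]
This proves (i), and shows that $\hat e\leq e_0+\gamma/3$.

By Lemma \ref{lem_filter}(a) with $y=\hat e$, we can compute a Hermitian operator on $W$ within $\delta$ of $\Pi_WP\Pi_W$. Since $2n\eta,\delta\leq\epsilon^2/4$, it has at least $m'$ eigenvalues not smaller than $1-\epsilon^2/2$. Every unit vector $\psi$ in the corresponding spectral subspace has $\langle\psi,P\psi\rangle\geq1-\epsilon^2$. By Lemma \ref{lem_overlap}, this subspace has dimension at most $N$. Output $m$ orthonormal vectors from it, or a basis if its dimension is below $m$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_step}}
\begin{proof}
Write $\Pi:=\Pi_V$, $W:=V\otimes\cH_{(j,k]}$, and $R:=(k,n]$.

\emph{The filter.}
Choose a piecewise polynomial $C^2$ function $f:\mathbb R\to[0,1]$, supported in $[a-\eta,2]$ and equal to $1$ on $[a,1]$, with $|f'|,|f''|\leq C\eta^{-2}$. Put $g(x):=f(x)/x$ and $g(0):=0$, so that $0\leq g\leq2$. Define
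\[
F:=f(\Pi P\Pi)=\Pi P\,g(P\Pi P)\,P\Pi.
\]
By viability, $F$ has the eigenvalue $1$ with multiplicity at least $m'$. Moreover,
\begin{equation}\label{eq_range}
\langle\phi,P\phi\rangle\geq(a-\eta)\|\phi\|^2\qquad(\phi\in\Ran F).
\end{equation}

The algorithm has no access to $F$. It uses the operators
\[
\Gamma:=\sum_\nu w_\nu U_{k,\nu}\Pi U_{k,\nu}^*,\qquad G:=\Pi\,g(\Gamma),
\]
which act on $[1,k]$ only. On $\cH_{[1,k]}$, the Hermitian operator $\Gamma$ is a linear combination of polynomially many rank-one projections onto known MPS. It can be diagonalized on their span by means of their Gram matrix. Since $g(0)=0$, we can compute $G\psi\in W$ for any MPS $\psi$ at polynomial cost.

For Hermitian $A,A'$ and any $X$, Duhamel's formula gives $\|e^{itA}X-Xe^{itA'}\|\leq|t|\,\|AX-XA'\|$. Also $\int|t\hat g(t)|\,dt\leq C(\|g'\|_{L^2}+\|g''\|_{L^2})\leq C\eta^{-2}$. Take $A=\Gamma$, $A'=P\Pi P$, and $X=P$. Lemma \ref{lem_filter}(b) then gives $\|g(\Gamma)P-Pg(P\Pi P)\|\leq C\delta/\eta^2$. For small $c$ it follows that
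\begin{equation}\label{eq_factor}
\|F-GP\Pi\|\leq C\delta/\eta^2\leq\epsilon_*,\qquad\|G\|\leq2.
\end{equation}
Thus $F$ is obtained from $P$, up to a small error, by multiplying with operators on the left of the cut $k$.

\emph{Selection of representatives.}
Put $\mu:=1/(32D_*)$. Start with the subspace $Y=\{0\}$ of $W$ and perform $J:=\lceil2m/\mu\rceil$ rounds, stopping early if $Y=W$. In one round, let $\Pi':=\Pi-\Pi_Y$. For each $\Sigma\in\mathcal S_k$, compute a unit eigenvector for the largest eigenvalue of $\Real(\Pi'G\Sigma\Pi')$ on $W\ominus Y$. Then add all these vectors to $Y$.

We claim that, for the final $Y$,
\begin{equation}\label{eq_selected}
\Pi_YF\Pi_Y\ \text{ has at least $m'$ eigenvalues in }[\mu/2,1].
\end{equation}

Suppose first that $\|\Pi'F\Pi'\|\leq1/4$ at some stage. This includes the case of an early stop. The bound persists as $Y$ grows, so at the end
\[
F^{1/2}\Pi_YF^{1/2}=F-F^{1/2}\Pi'F^{1/2}\geq F-\tfrac14I.
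\]
This operator has $m'$ eigenvalues not smaller than $3/4$. Its nonzero eigenvalues are those of $\Pi_YF\Pi_Y$, which proves \eqref{eq_selected}.

Suppose instead that $X:=\Pi'F\Pi'$ has norm greater than $1/4$ in every round. By \eqref{eq_factor}, $X$ is within $3\epsilon_*$ of $\Real(\Pi'GK_{\epsilon_*}\Pi')$, whose Schmidt rank is at most $2D_*$. Apply Lemma \ref{lem_slice} with the two factors exchanged. By \eqref{eq_star}, there is a unit vector $u\in\cH_R$ with
\[
\|\langle u|X|u\rangle\|\geq\frac{1/4-9D_*\epsilon_*}{2D_*}\geq2\mu.
\]
Let $\Sigma$ be given by Lemma \ref{lem_net} for this $u$. Then \eqref{eq_factor} gives
\[
\|\langle u|X|u\rangle-\Real(\Pi'G\Sigma\Pi')\|\leq5\epsilon_*.
\]
The vector $v$ selected for $\Sigma$ therefore satisfies $\langle v\otimes u,F(v\otimes u)\rangle\geq2\mu-10\epsilon_*\geq\mu$.

Vectors selected in different rounds are orthogonal. So $Y\otimes\cH_R$ contains $J$ orthonormal vectors in which $F$ has expectation at least $\mu$. The compression of $F$ to their span has eigenvalues in $[0,1]$ with mean at least $\mu$. At least $J\mu/2\geq m$ of them are not smaller than $\mu/2$. The min--max principle gives \eqref{eq_selected} in this case too.

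\emph{The new subspace.}
Define
\[
V':=\operatorname{span}\{GAU_{k,\nu}v\;:\;v\in Y,\ \nu\text{ arbitrary},\ A\text{ a matrix unit on }(k-r,k]\}\subset W.
\]
Its dimension is at most $d^{2r}J|\mathcal S_k|$ times the number of indices $\nu$. This is $m\cdot\poly(n/\epsilon)$, independently of $V$.

By \eqref{eq_selected}, there is an $m'$-dimensional subspace $\Xi\subset Y\otimes\cH_R$ on which $\|F\xi\|\geq(\mu/2)\|\xi\|$. By \eqref{eq_factor} and Lemma \ref{lem_filter}(c), the vector $F\xi$ lies within $C\delta\eta^{-2}\|\xi\|$ of $V'\otimes\cH_R$. Hence, for small $c$, every unit vector $\phi$ in the $m'$-dimensional space $F\Xi$ satisfies
\[
\|(I-\Pi_{V'})\phi\|\leq\frac{C\delta}{\mu\eta^2}\leq\frac\eta2.
\]
Together with \eqref{eq_range}, this gives $\langle\phi,\Pi_{V'}P\Pi_{V'}\phi\rangle\geq a-2\eta$. By the min--max principle, $V'$ is $(a-2\eta)$-viable.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem_agsp}}\label{S_agsp}
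\begin{proof}
Write $\tau=\tau(\epsilon)$ and $\Lambda=\log(2d/\gamma)$. Choose
\[
\ell:=\lceil\gamma^{-1}\Lambda^3\tau^{3/4}\rceil,\qquad M:=C_0S_0\tau.
\]
Each of $\ell$, $\log(1/\epsilon)$, and $\log(1/\gamma)$ is at most $2S_0\tau$. So a large absolute constant $C_0$ gives $\zeta\leq\epsilon/2$ in Lemma \ref{lem_trunc}. By that lemma, $\bar H-e_0'+\gamma/4$ has spectrum in $[0,\gamma/2]$ on $\Ran\bar P$, and in $[\gamma,B]$ on the orthogonal complement.

Let $T_j$ be the Chebyshev polynomial of degree $j=\lceil\sqrt{B/\gamma}\,\rceil$, and put $\theta(x):=T_j(1+2(\gamma-x)/B)$. Then $|\theta|\leq1$ on $[\gamma,B]$. For $y\geq0$ we have $1+j^2y\leq T_j(1+y)\leq\cosh(j\sqrt{2y})$, so $2\leq\theta\leq28$ on $[0,\gamma/2]$.

Consider $J$ independent coins of bias $(\theta+1)/29$. The probability of at least $5J/58$ heads is a polynomial in $\theta$ of degree at most $J$. By Hoeffding's inequality, for $J=\lceil C\log(2/\epsilon)\rceil$ it is within $\epsilon/2$ of $0$ when $|\theta|\leq1$, and within $\epsilon/2$ of $1$ when $2\leq\theta\leq28$. Composition gives $\mathfrak q$ with $\|\mathfrak q(\bar H-e_0')-\bar P\|\leq\epsilon/2$ and degree
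\[
q\leq C\sqrt{S_0\tau/\gamma}\;S_0\tau\leq C\ell^2.
\]

It remains to bound the Schmidt rank, which we do as in \cite{AKLV}. Let $b=2\ell+1$. Expand a power $\bar H^i$, $i\leq q$, and group the words by the numbers $m_x$ of occurrences of $h_x$, $|x-k|\leq\ell$. There are at most $(q+1)^b$ groups. In each group some bond $x$ has $m_x\leq q/b$.

Multiply each of the other terms $h_y$ by a $(q+1)$th root of unity. By discrete Fourier inversion, the sum of the group is a linear combination of at most $(q+1)^{b-1+m_x}$ products
\[
A^{i_0}h_xA^{i_1}\cdots h_xA^{i_{m_x}}.
\]
Here $A$ is a sum of two operators acting on opposite sides of the bond $x$. Across this bond, each power of $A$ has Schmidt rank at most $q+1$, and $h_x$ has Schmidt rank at most $d^2$. Moving the cut from $x$ to $k$ costs a factor at most $d^{2\ell}$. Summing over all terms, we find
\[
\log\SR(K_\epsilon)\leq C(\ell+q/\ell)\log(d(q+1))\leq C\ell\log(d\ell)\leq C\Theta(\epsilon).\qedhere
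\]
\end{proof}

\section{Proofs of Lemmas \ref{lem_net} and \ref{lem_filter}}\label{S_filters}
For an interval $A$, let $H_A$ be the sum of the terms supported in $A$. We use two consequences of the Lieb--Robinson bound established in \cite{Osborne}. Let $\delta'\in(0,1/2)$ and $r\geq C(|t|+\log(n/\delta'))$.
\begin{itemize}
\item[(O1)] The unitary $e^{itH}\big(e^{-itH_{[1,k]}}\otimes e^{-itH_{(k,n]}}\big)$ is within $\delta'$ of a unitary supported in $(k-r,k+r]$.
\item[(O2)] The unitary $e^{itH_{[1,k]}}$ is within $\delta'$ of a two-layer circuit whose gates act on $O(r)$ consecutive sites. This circuit is an MPO of bond dimension $d^{O(r)}$ and can be computed in $nd^{O(r)}$ operations.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lem_net}]
It suffices to approximate the slices of $K_{\epsilon_*}$ within $\epsilon_*$. The parameters $\ell,M,\mathfrak q$ are now constants, and $e_0'$ is bounded. Expand $K_{\epsilon_*}$ into words. Each slice $\langle u|K_{\epsilon_*}|u\rangle$ is then a linear combination of words in $\bar H_-$ and the matrix units of the sites in $[k-\ell,k]$. The number of words, their lengths, and their coefficients are bounded in terms of $d,\gamma$. Rounding the coefficients to a grid of constant size changes the slice by at most $\epsilon_*/2$.

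Since $H_-\geq0$, we have $\bar H_-=M-\max(M-|H_-|,0)$. The tent function has an integrable Fourier transform. Truncating the Fourier integral and taking a Riemann sum approximates $\bar H_-$, to any constant accuracy, by a combination of $O(n)$ operators $e^{itH_-}$ with $|t|=O(1)$. By (O2), this gives an MPO of polynomial size, computable once $e_-$ is known. Substituting it into the words, whose lengths are bounded, costs a further error of at most $\epsilon_*/2$.

Let $\mathcal S_k$ consist of the resulting MPOs for all grid points and all possible values $e_-\in\{0,\dots,n\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_filter}]
Let $\chi$ be the even trapezoid function equal to $1$ for $|x|\leq5\gamma/12$ and to $0$ for $|x|\geq7\gamma/12$. Write $\chi(x)=\int w(t)e^{itx}dt$. Then $w$ is real, $\|w\|_{L^1}\leq C$, and $w,w'$ are bounded.

If $|s|\leq\gamma/12$, then $\chi(x-s)$ equals $1$ for $|x|\leq\gamma/3$ and $0$ for $|x|\geq2\gamma/3$. Computing in an eigenbasis of $H$, we obtain for $y\in[e_0,e_0+\gamma/3]$ and every $A$ that
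\[
\int w(t)e^{-ist}e^{it(H-y)}dt=P,\qquad
\int w(t)e^{-ist}e^{itH}Ae^{-itH}P\,dt=PAP.
\]
For arbitrary $s$, the two integrals have norms at most $C$ and $C\|A\|$.

Put $\lambda:=\log(1/\delta')$, and average over a centered Gaussian $s$ of variance $\gamma^2/(288\lambda)$. The event $|s|>\gamma/12$ has probability at most $2\delta'$. So both identities hold, with errors $C\delta'$ and $C\delta'\|A\|$, for the real kernel $w(t)e^{-\gamma^2t^2/(576\lambda)}$. Restricting to $|t|\leq24\lambda/\gamma$ adds errors of the same size. So does passing to a Riemann sum with $\poly(n/\delta')$ points, since the integrands have Lipschitz constants $O(n)$ and $O(n)\|A\|$. This defines $t_\nu$ and $w_\nu$, with $\sum_\nu|w_\nu|\leq C$.

Choose $r=O(\log(n/\delta'))$ so that (O1) and (O2) hold at all times $\pm t_\nu$, and let $U_{k,\nu}$ be the circuit in (O2). Then (a) follows from the first identity. Part (c) follows from the first identity and (O1) at the times $t_\nu$. Part (b) follows from the second identity and (O1) at the times $-t_\nu$, because $A$ commutes with operators supported in $(k-r,n]$. Taking $\delta'=\delta/C$ completes the proof.
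\end{proof}

\end{document}
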